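\documentclass{amsart}

\usepackage[colorlinks=true, urlcolor=black, citecolor=black, linkcolor=black]{hyperref}
\usepackage{amssymb}

\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}

\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{xpl}[thm]{Example}

\title{Cantor Actions and Ample Groupoids with the Same C*-Algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every free action of a countably infinite group on the Cantor set shares its full and reduced crossed products with continuum many pairwise non-conjugate free Cantor actions of the same group. No amenability is assumed. These actions can even be chosen so that no two are continuously orbit equivalent, precisely when the group is not locally finite. More generally, every principal ample groupoid which is not AF has continuum many inequivalent extensions with the same twisted C*-algebras. Hence a separable C*-algebra with a unique Cantor spectrum diagonal, up to automorphism, must be AF.
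\end{abstract}

\maketitle

\section*{Introduction}

\subsection*{Background}

By the work of Kumjian and Renault (see \cite{Kumjian1986} and \cite{Renault2008}), a topologically principal Hausdorff \'etale groupoid can be recovered from its reduced C*-algebra together with its Cartan subalgebra. In \cite{Bice2023}, Bice makes the reduced C*-algebra into a functor on Fell bundles. He closes by pointing out that this functor forgets information, so a noncommutative Gelfand duality has to be formulated for C*-algebras carrying extra structure.

One might still hope that nothing is forgotten when the dynamics is sufficiently rigid. This is what happens for von Neumann algebras. The factor of a free ergodic probability measure preserving action of a non-abelian free group has only one Cartan subalgebra up to unitary conjugacy (see \cite{OzawaPopa2010} and \cite{PopaVaes2014}), and the factor of a Bernoulli action of an ICC property (T) group even remembers the action itself (see \cite{Ioana2011}). Similar rigidity occurs for non-separable C*-algebras like uniform Roe algebras (see \cite{SpakulaWillett2013}). To what extent groupoid models of C*-algebras are unique is one of the two guiding questions of Li and Renault in \cite{LiRenault2019}. In the separable case, the natural candidates for rigidity are free actions of very non-amenable groups on the Cantor set. Their crossed products are typically not nuclear, so classification theory cannot be used to produce other models.

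Our goal is to show that there is no such rigidity, even if we only compare actions of \emph{the same group on the same space}. Specifically, every free action of a countably infinite group $G$ on the Cantor set $X$ has continuum many pairwise non-conjugate extensions, again free actions on Cantor sets $Y$, such that
\[\mathcal{C}(Y)\rtimes_\mathsf{r}G\cong\mathcal{C}(X)\rtimes_\mathsf{r}G\qquad\text{and}\qquad\mathcal{C}(Y)\rtimes G\cong\mathcal{C}(X)\rtimes G\]
(see Theorem \ref{Actions} and Corollary \ref{FreeActions}). These extensions are at most two-to-one and have the same invariant measures as $X$. They are minimal if $X$ is minimal and subshifts if $X$ is a subshift. If $G$ is not locally finite, we can also ensure that no two of them are continuously orbit equivalent. This is sharp, because for locally finite $G$ the crossed product does determine a free Cantor action up to continuous orbit equivalence, by Krieger's theorem in \cite{Krieger1980}.

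In fact we work with Fell line bundles over ample groupoids, which need not be Hausdorff, and we handle the full, reduced and essential C*-algebras at once (see Theorem \ref{Main}). For principal groupoids, the conclusion is that only AF groupoids can be determined by their C*-algebras. Accordingly, any separable non-AF C*-algebra with a Cantor spectrum diagonal has continuum many which are pairwise non-conjugate (see Corollary \ref{Diagonals}).

\subsection*{Related Work}

For minimal actions of $\mathbb{Z}$, the existence of continuum many inequivalent Cantor systems with a given crossed product is known. It follows from the Giordano-Putnam-Skau theorem in \cite{GiordanoPutnamSkau1995} and the realisation of arbitrary entropies within a strong orbit equivalence class in \cite{BoyleHandelman1994} and \cite{Sugisaki2007}. Li and Renault found infinitely many inequivalent Cantor spectrum Cartan subalgebras in unital UCT Kirchberg algebras in \cite[\S5]{LiRenault2019}, as well as Cartan subalgebras of different dimensions in many $\mathcal{Z}$-stable algebras. More recently, Kopsacheilis and Winter found countably many non-conjugate Cantor spectrum diagonals in the CAR algebra in \cite{KopsacheilisWinter2025}. Extensions which leave K-theory unchanged appear in \cite{DeeleyPutnamStrung2021}, although there the fibres are connected, and the K-theory of factor groupoids is studied in \cite{Putnam2021}. The isomorphisms in this literature mostly come from classification or tensorial absorption, neither of which is available in our generality.

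Several of our tools are borrowed. The towers go back to Glimm in \cite{Glimm1961}, and the idea of altering a groupoid along a thin closed set comes from the absorption theorem in \cite{GiordanoPutnamSkau2004}. We colour the towers by the Thue-Morse sequence, adding markers in the spirit of \cite{GaoJacksonSeward2016}. Our unitaries are slowly varying rotations as in Berg's technique from \cite{Berg1974}. That approximately central unitaries can be built near a single pure state, without any nuclearity, was discovered in \cite{KishimotoOzawaSakai2003}. The isomorphisms then come from Elliott's intertwining argument.

\subsection*{Motivation}

To see where the isomorphisms come from, first let $G=\bigoplus_\mathbb{N}\mathbb{Z}_2$ act on $X=\prod_\mathbb{N}\mathbb{Z}_2$ by flipping digits. Let $Y=X\times\mathbb{Z}_2$, where flipping any one digit also flips the extra bit. Then $\mathcal{C}(Y)\rtimes G$ is generated by $\mathcal{C}(X)\rtimes G$ and the projection $e$ which reads the extra bit. Consider the unitary which flips the $m$th digit, along with the extra bit, exactly when these two disagree. It conjugates $e$ to the projection reading the $m$th digit, which lies in $\mathcal{C}(X)$. For large $m$, it also almost commutes with any given element of $\mathcal{C}(X)\rtimes G$. Composing infinitely many such unitaries deforms the inclusion $\mathcal{C}(X)\rtimes G\subseteq\mathcal{C}(Y)\rtimes G$ into an isomorphism.

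Now any action with a free recurrent point contains a copy of this system on a nowhere dense set $K$. So we can try doubling just the points in the orbit of $K$. The flip above is then supported near $K$ and is far from commuting with the group. To fix this, we repeat it on a large finite number of disjoint translates of a neighbourhood of $K$, letting it fade out to the identity as we move away. One might expect this to require F{\o}lner sets. But because the translates are disjoint, the norm of a commutator is the \emph{maximum} of the errors made along the way rather than their sum. So any slowly decaying function will do, and these exist on every group.

\section{Preliminaries}

\subsection{Ample Groupoids}

By an \emph{ample groupoid} we mean a second countable \'etale groupoid $\Gamma$ whose unit space $X=\Gamma^0$ is locally compact, Hausdorff and totally disconnected. We do not require $\Gamma$ itself to be Hausdorff. As in \cite{Bice2023}, a \emph{slice} is a subset on which the source $\mathsf{s}$ and range $\mathsf{r}$ are injective. The compact open slices form a basis which is closed under products and inverses. By second countability, $\Gamma$ has only countably many compact open subsets.

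For $S\subseteq\Gamma$ and $U\subseteq X$, let $S\cdot U=\mathsf{r}[SU]$. So $\Gamma\cdot y$ is the orbit of $y\in X$, while $S\cdot y$ is a single point when $S$ is a slice and $y\in\mathsf{s}[S]$. We call $y$ \emph{free} if $y\Gamma y=\{y\}$. We call $\Gamma$ \emph{principal} if all units are free, \emph{topologically principal} if the free units are dense and \emph{minimal} if all orbits are dense.

\begin{dfn}
A \emph{gauge} on $\Gamma$ is a sequence $(C_k)_{k\geq1}$ of compact open sets with
\[C_k=C_k^{-1}\subseteq C_{k+1}\qquad\text{and}\qquad C_jC_k\subseteq C_{j+k}.\]
A \emph{word gauge} is one of the form $C_k=C^k$, where $C=C^{-1}\supseteq\mathsf{s}[C]$.
\end{dfn}

Any gauge yields a $[0,\infty]$-valued metric on $X$, given for distinct units by
\[d(y,z)=\inf\{k:yC_kz\neq\emptyset\}.\]
This measures distance along orbits and is unrelated to the topology of $X$. Its balls of finite radius are finite, as each $C_k$ is covered by finitely many slices.

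\begin{dfn}
We call $x\in X$ \emph{recurrent} for a gauge if every neighbourhood of $x$ contains some $y$ with $0<d(x,y)<\infty$.
\end{dfn}

As balls are finite, we can then take $d(x,y)$ to be finite but arbitrarily large.

\subsection{Line Bundles}

By a \emph{line bundle} we mean a Fell bundle $\rho:B\twoheadrightarrow\Gamma$ which is a locally trivial complex line bundle with continuous norm. These correspond to twists over $\Gamma$. Let $\mathcal{C}^\rho(S)$ denote the continuous sections on a compact open slice $S$, extended by zero. Together these span a *-algebra $\mathcal{C}^\rho_\mathsf{c}$ under convolution, which contains $\mathcal{C}_\mathsf{c}(X)$. As $S$ is compact, Hausdorff and totally disconnected, we always have a \emph{unitary section} on $S$, i.e. some $t\in\mathcal{C}^\rho(S)$ with $t^*t=1_{\mathsf{s}[S]}$ and $tt^*=1_{\mathsf{r}[S]}$.

If $a\in\mathcal{C}^\rho(S)$ then $a^*a$ lies in the C*-algebra $\mathcal{C}(\mathsf{s}[S])$, so every C*-seminorm on $\mathcal{C}^\rho_\mathsf{c}$ satisfies $\|a\|\leq\|a\|_\infty$. We will consider the following separable C*-algebras.
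\begin{enumerate}
\item The \emph{full} algebra $\mathcal{C}^\rho_\mathsf{f}$ is the completion of $\mathcal{C}^\rho_\mathsf{c}$ in its largest C*-norm.
\item The \emph{reduced} algebra $\mathcal{C}^\rho_\mathsf{r}$ is the completion in the $\mathsf{b}$-norm, i.e. the supremum over $y\in X$ of the norm of convolution on $\ell^2$-sections over $\Gamma y$. This dominates the $\infty$-norm and we view $\mathcal{C}^\rho_\mathsf{r}$ as an algebra of sections, as in \cite{Bice2023}.
\item The \emph{essential} algebra $\mathcal{C}^\rho_\mathsf{e}$ is the quotient of $\mathcal{C}^\rho_\mathsf{r}$ by the ideal of sections with meagre support (see \cite{KwasniewskiMeyer2021} and \cite{Bice2023}).
\end{enumerate}

\subsection{Extensions}

Say $\Gamma$ acts continuously on a second countable, locally compact, Hausdorff and totally disconnected space $Y$, with a proper surjective anchor map $p:Y\twoheadrightarrow X$. We then call the ample groupoid
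\[\Gamma\ltimes Y=\{(\gamma,y)\in\Gamma\times Y:\mathsf{s}(\gamma)=p(y)\}\]
an \emph{extension} of $\Gamma$. The projection $\phi:\Gamma\ltimes Y\twoheadrightarrow\Gamma$ is an \'etale morphism in the sense of \cite{Bice2023}. Any line bundle $\rho$ over $\Gamma$ pulls back to a line bundle $\rho_\phi$ over $\Gamma\ltimes Y$. Pulling back sections is an injective *-homomorphism, which we treat as an inclusion
\[\mathcal{C}^\rho_\mathsf{c}\subseteq\mathcal{C}^{\rho_\phi}_\mathsf{c}.\]
Likewise, any gauge $(C_k)$ pulls back to a gauge $(\phi^{-1}[C_k])$. Word gauges pull back to word gauges, as $\phi^{-1}[C^k]=\phi^{-1}[C]^k$.

To turn inclusions into isomorphisms we use the following standard result (see \cite[Proposition 2.3.5]{Rordam2002}), whose short proof we recall.

\begin{prp}\label{Intertwining}
Let $A\subseteq A'$ be separable C*-algebras. Say we have unitaries $(u_n)$ in the unitisation of $A'$ such that, for all $a\in A$ and $b\in A'$,
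\[\|u_na-au_n\|\rightarrow0\qquad\text{and}\qquad\mathrm{dist}(u_n^*bu_n,A)\rightarrow0.\]
Then we have an isomorphism $\Psi:A\rightarrow A'$ which is approximately unitarily equivalent to the inclusion. In particular, $\Psi^{-1}[I]=A\cap I$, for every closed ideal $I\subseteq A'$.
\end{prp}

\begin{proof}
Take dense sequences $(a_j)\subseteq A$ and $(b_j)\subseteq A'$. Recursively choose $v_k$ from among the $u_n$, as well as $c_{jk}\in A$ for $j\leq k$, so that $w_k=v_1\cdots v_k$ satisfies $\|w_k^*b_jw_k-c_{jk}\|<1/k$ and so that $\|v_ka-av_k\|<2^{-k}$ whenever $a=a_j$ with $j\leq k$ or $a=c_{jl}$ with $j\leq l<k$. Then $\Psi(a)=\lim_kw_kaw_k^*$ defines an isometric *-homomorphism. It is onto, as $\|\Psi(c_{jk})-b_j\|\leq2^{-k}+1/k$. Lastly, $\Psi(a)$ and $a$ have the same norm in every quotient of $A'$.
\end{proof}

\section{Towers and Colourings}\label{Construction}

For this section and the next we make the following standing assumption.
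\begin{center}
\textbf{$\Gamma$ is an ample groupoid with a gauge $(C_k)$ and a free recurrent unit $x$.}
\end{center}
Enumerate the compact open slices of $\Gamma$ as $T_1,T_2,\ldots$ and fix a metric $\mathsf{m}$ inducing the topology of $X=\Gamma^0$. Let $\Omega=\Gamma\cdot x$. As $x$ is free, there is exactly one arrow from any point of $\Omega$ to any other. For each $\omega\in\Omega$, fix a compact open slice $S_\omega$ containing the arrow from $x$ to $\omega$, taking $S_x\subseteq X$.

\subsection{Small Neighbourhoods}

First we note that, close to $x$, the groupoid looks like the orbit of $x$.

\begin{dfn}
Take finite $F\subseteq\Omega$ and compact open $C\subseteq\Gamma$. A compact open neighbourhood $U\subseteq\bigcap_{\omega\in F}\mathsf{s}[S_\omega]$ of $x$ is \emph{$(F,C)$-small} if the sets $S_\omega\cdot U$, for $\omega\in F$, are disjoint and, for all $\omega,\omega'\in F$,
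\begin{equation}\label{Small}
(S_{\omega'}\cdot U)\,C\,(S_\omega\cdot U)=\begin{cases}S_{\omega'}US_\omega^{-1}&\text{if }\omega'C\omega\neq\emptyset\\\emptyset&\text{otherwise}.\end{cases}
\end{equation}
\end{dfn}

If $C\subseteq X$, this says that $S_\omega\cdot U$ is contained in $C$ when $\omega\in C$ and is disjoint from $C$ otherwise.

\begin{lem}\label{SmallExists}
Every sufficiently small compact open neighbourhood of $x$ in $X$ is $(F,C)$-small.
\end{lem}

\begin{proof}
Disjointness holds for small $U$ because $X$ is Hausdorff. Now let $\gamma$ be the arrow from $\omega$ to $\omega'$, which lies in the open slice $N=S_{\omega'}S_\omega^{-1}$. Let $C'=C\setminus N$ if $\gamma\in C$ and $C'=C$ otherwise. Then $C'$ is compact, so its image under $(\mathsf{r},\mathsf{s})$ is a closed subset of $X\times X$, and this image does not contain $(\omega',\omega)$. Thus $(S_{\omega'}\cdot U)C'(S_\omega\cdot U)=\emptyset$, for small $U$. This proves \eqref{Small} when $\gamma\notin C$. When $\gamma\in C$, it shows that the left side is contained in $N(S_\omega\cdot U)=S_{\omega'}US_\omega^{-1}$. The reverse inclusion holds for small $U$ because $C$ is then a neighbourhood of $\gamma$.
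\end{proof}

\subsection{The Tower}\label{TheTower}

Let $W_n$ denote the subsets of $\{1,\ldots,n\}$. We will construct decreasing compact open neighbourhoods $U_n\subseteq K_n$ of $x$, for $n\geq0$, and compact open slices $\sigma_n$ with source and range $K_n$, for $n\geq1$. For $w=\{j_1<\cdots<j_k\}$, we write $\sigma_w=\sigma_{j_1}\cdots\sigma_{j_k}$, with $\sigma_\emptyset=K_0$. We will ensure that the slices $\sigma_1K_n,\ldots,\sigma_nK_n$ commute, that each is its own inverse and that
\begin{equation}\label{Levels}
K_n=\bigsqcup_{w\in W_n}\sigma_w\cdot U_n.
\end{equation}
In other words, $K_n$ is a copy of $\mathbb{Z}_2^n\times U_n$ on which $\sigma_j$ flips the $j$th digit.

Let $U_0=K_0$ be any compact open neighbourhood of $x$ in $X$. Given stage $n-1$, we proceed in four steps.

\medskip\noindent\emph{Step 1.} Choose $q_1,\ldots,q_5\in\Omega\cap U_{n-1}$ with $q_3=x$ such that
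\begin{equation}\label{Spacing}
\delta_{j-1}<d(q_i,q_j)\leq\delta_j<\infty\qquad\text{whenever }i<j,
\end{equation}
where $\delta_j$ is the $d$-diameter of $\{q_1,\ldots,q_j\}$. To do this, take $y\in U_{n-1}$ with $0<k=d(x,y)<\infty$. Take a compact open slice $T\subseteq C_k$, containing the arrow from $x$ to $y$, whose source and range are disjoint subsets of $U_{n-1}$. By recurrence, we have $q_1\in\mathsf{s}[T]$ with $2k<d(x,q_1)<\infty$. Setting $q_2=T\cdot q_1$, we get $0<d(q_1,q_2)\leq k<d(q_i,x)$, for $i=1,2$. Now use recurrence to pick $q_4$ and then $q_5$ sufficiently far from the previous points.

\medskip\noindent\emph{Step 2.} Let
\[\Omega_n=\{\sigma_w\cdot x:w\in W_{n-1}\}\cup\{\sigma_w\cdot q_5:w\in W_{n-1}\}.\]
Make $\Omega$ into a locally finite graph by joining $\omega$ to $T_i\cdot\omega$, whenever $i\leq n$ and $\omega\in\mathsf{s}[T_i]$. Writing $k(\omega)$ for the graph distance from $\omega$ to $\Omega_n$, let
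\[\lambda_n(\omega)=\max(0,1-k(\omega)/n)\qquad\text{and}\qquad F_n=\{\omega:k(\omega)\leq n\}\cup\{q_1,\ldots,q_5\}.\]
So $\lambda_n$ equals $1$ on $\Omega_n$ and changes by at most $1/n$ along each edge. The finite set $F_n$ contains the support of $\lambda_n$ and all its neighbours.

\medskip\noindent\emph{Step 3.} Choose a compact open neighbourhood $U_n$ of $x$ so small that
\begin{enumerate}
\item[(a)] $U_n$ is $(F_n,C)$-small when $C$ is $U_{n-1}$, when $C$ is $C_k$ with $k\leq\delta_5$, and when $C$ is $T_i$, $\mathsf{s}[T_i]$ or $\mathsf{r}[T_i]$ with $i\leq n$.
\item[(b)] $\sigma_wS_qU_n=S_{\sigma_w\cdot q}U_n$, for $w\in W_{n-1}$ and $q\in\{x,q_5\}$.
\item[(c)] $S_\omega\cdot U_n$ has $\mathsf{m}$-diameter less than $1/n$, for $\omega\in\Omega_n$.
\end{enumerate}
Here (a) is possible by Lemma \ref{SmallExists}. Also (b) is possible because two open slices containing the same arrow agree over some neighbourhood of its source. By (a), we have five disjoint subsets of $U_{n-1}$ given by
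\[Q_{n,j}=S_{q_j}\cdot U_n.\]

\medskip\noindent\emph{Step 4.} The slice $\tau=S_{q_5}U_n\cup(S_{q_5}U_n)^{-1}$ swaps $Q_{n,3}=U_n$ and $Q_{n,5}$. Let
\[\sigma_n=\bigcup_{w\in W_{n-1}}\sigma_w\tau\sigma_w^{-1}\qquad\text{and}\qquad K_n=\mathsf{s}[\sigma_n].\]
Identifying $K_{n-1}$ with $\mathbb{Z}_2^{n-1}\times U_{n-1}$, the slice $\sigma_n$ just applies $\tau$ in the second coordinate. It is thus its own inverse and commutes with the previous flips, and \eqref{Levels} holds. This completes the recursion.

\medskip
Note that $K_n\cap U_{n-1}=Q_{n,3}\cup Q_{n,5}$ and that (b) yields
\begin{equation}\label{SameSlices}
\Omega_n=\{\sigma_w\cdot x:w\in W_n\}\qquad\text{and}\qquad\sigma_wU_n=S_{\sigma_w\cdot x}U_n\quad\text{for }w\in W_n.
\end{equation}
In particular, each set $\sigma_w\cdot U_n$ in \eqref{Levels} has $\mathsf{m}$-diameter less than $1/n$. For $m>n$, the slice $\sigma_m$ does not move any point out of the set $\sigma_w\cdot U_n$ containing it. Now let
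\[K=\bigcap_nK_n\qquad\text{and}\qquad X_0=X\setminus\Gamma\cdot K.\]
So $K$ is a compact set containing $x$ which is invariant under every $\sigma_n$.

\begin{prp}\label{Thin}
Every arrow in $K\Gamma K$ lies in some $\sigma_w$. For $y\in K$, the points $\sigma_w\cdot y$ are distinct for distinct finite sets $w$. Moreover, $X_0$ is a dense $G_\delta$ subset of $X$ which is conull for every invariant Radon measure.
\end{prp}

\begin{proof}
Any $\gamma\in K\Gamma K$ lies in some $T_n$. Take $w,w'\in W_n$ with $\mathsf{s}(\gamma)\in\sigma_w\cdot U_n$ and $\mathsf{r}(\gamma)\in\sigma_{w'}\cdot U_n$. As $U_n$ is $(F_n,T_n)$-small, \eqref{SameSlices} yields $\gamma\in\sigma_{w'}U_n\sigma_w^{-1}\subseteq\sigma_{w\triangle w'}$. The second statement is immediate from \eqref{Levels}.

Any neighbourhood of a point of $K$ contains $\sigma_w\cdot U_{n-1}$, for some $n$ and $w\in W_{n-1}$. It thus contains $\sigma_w\cdot Q_{n,1}$, which is disjoint from $K_n$. So $K$ is nowhere dense. If $\mu$ is an invariant Radon measure then the five sets $Q_{n,j}$ have equal measure, so $\mu(K_n)\leq\frac{2}{5}\mu(K_{n-1})$ and hence $\mu(K)=0$. Now just note that $\Gamma\cdot K=\bigcup_iT_i\cdot K$.
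\end{proof}

\subsection{Colourings}

Fix $E\subseteq\mathbb{N}=\{1,2,\ldots\}$ and define \emph{markers} $M_n\subseteq U_{n-1}\setminus K_n$ by
\[M_n=\begin{cases}Q_{n,1}\cup Q_{n,2}\cup Q_{n,4}&\text{if }n\in E\\Q_{n,1}\cup Q_{n,2}&\text{if }n\notin E.\end{cases}\]
Define $\theta=\theta_E:X\setminus K\rightarrow\mathbb{Z}_2$ to be $0$ outside $K_0$ and, on each $K_{n-1}\setminus K_n$, by the Thue-Morse rule
\[\theta(\sigma_w\cdot y)=1_{M_n}(y)+|w|\qquad\text{for }y\in U_{n-1}\setminus K_n\text{ and }w\in W_{n-1}.\]
Then $\theta$ is locally constant and $\theta(\sigma_n\cdot y)=\theta(y)+1$, for all $y\in K_n\setminus K$.

\begin{dfn}
A \emph{colouring} of an orbit $O$ is a function $f:O\rightarrow\mathbb{Z}_2$ which agrees with $\theta$ on $O\setminus K$ and satisfies
\begin{equation}\label{Odd}
f(\sigma_n\cdot y)=f(y)+1\qquad\text{for all }n\in\mathbb{N}\text{ and }y\in O\cap K_n.
\end{equation}
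\end{dfn}

An orbit in $X_0$ has exactly one colouring. By Proposition \ref{Thin}, any other orbit $O$ has exactly two, which differ at every point of $O\cap K$. Let
\[Y=Y_E=\{(y,f):y\in X\text{ and }f\text{ is a colouring of }\Gamma\cdot y\}.\]
Then $\Gamma$ acts on $Y$ by $\gamma\cdot(\mathsf{s}(\gamma),f)=(\mathsf{r}(\gamma),f)$, with anchor map $p(y,f)=y$. Let
\[V=V_E=\{(y,f)\in Y:f(y)=1\}\subseteq p^{-1}[K_0].\]
We topologise $Y$ by identifying it with its image under the injection
\begin{equation}\label{Embedding}
\big(p,(1_{T_i^{-1}\cdot V})_{i\in\mathbb{N}}\big):Y\rightarrow X\times\mathbb{Z}_2^\mathbb{N}.
\end{equation}
So the $i$th coordinate of $(y,f)$ is $f(T_i\cdot y)$ if $y\in\mathsf{s}[T_i]$ and $0$ otherwise.

\begin{prp}\label{IsExtension}
The groupoid $\Delta_E=\Gamma\ltimes Y$ is an extension of $\Gamma$ and $V$ is compact and open. Moreover, $Y_0=p^{-1}[X_0]$ is a dense $G_\delta$ subset of $Y$ which $p$ maps homeomorphically onto $X_0$.
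\end{prp}

\begin{proof}
First we show that \eqref{Embedding} has closed range. Say the images of $(y_j,f_j)$ converge to $(y,(c_i))$. If $y\notin\mathsf{s}[T_i]$ then $c_i=0$. If $y\in\mathsf{s}[T_i]$ and $T_i\cdot y\notin K$ then $c_i=\theta(T_i\cdot y)$, as $\theta$ is locally constant. If $T_i\cdot y$ and $T_l\cdot y$ both lie in $K$ then the arrow $(T_ly)(T_iy)^{-1}$ lies in $\sigma_w$, for some $n$ and $w\in W_n$, by Proposition \ref{Thin}. As $\sigma_w$ and $K_n$ are open, for large $j$ we have
\[T_i\cdot y_j\in K_n\qquad\text{and}\qquad T_l\cdot y_j=\sigma_w\cdot(T_i\cdot y_j).\]
Thus $c_l=c_i+|w|$, by \eqref{Odd}. In particular, if $T_i\cdot y=T_l\cdot y$ then $w=\emptyset$ and $c_l=c_i$. So $f(T_i\cdot y)=c_i$ defines a colouring of $\Gamma\cdot y$, and $(y,f)$ has image $(y,(c_i))$.

It follows that $Y$ is locally compact and $p$ is proper. Taking $T_i=K_0$ shows that $V$ is clopen and hence compact. The action is continuous because the slices $T_i$ are closed under products. Being proper, $p$ is a closed map, so it restricts to a homeomorphism from $Y_0$ onto $X_0$.

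As $Y_0$ is invariant, for density it suffices to approximate each $(y,f)$ with $y\in K$. For each $n$, take $w\in W_n$ with $y\in\sigma_w\cdot U_n$ and pick $y_n\in X_0\cap(\sigma_w\cdot U_{n+1})$. Replacing $y_n$ by $\sigma_{n+1}\cdot y_n$ if necessary, we may assume that $\theta(y_n)=f(y)$. As $y_n\in\sigma_w\cdot U_n$, we have $y_n\rightarrow y$. As $p$ is proper, the points of $Y_0$ above the $y_n$ have a cluster point $(y,f')$. As $V$ is clopen, $f'(y)=f(y)$ and hence $f'=f$.
\end{proof}

\begin{cor}\label{Permanence}
The map $p$ is at most two-to-one, preserves isotropy groups and maps each orbit bijectively onto an orbit. It induces a bijection between invariant Radon measures, and a subset of $X$ is meagre precisely when its preimage is. If $\Gamma$ is Hausdorff, principal, topologically principal or minimal then so is $\Delta_E$. If $X$ is a Cantor set then so is $Y$.
\end{cor}

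\begin{proof}
The first sentence is immediate from the definition of $Y$, as are the claims about Hausdorff and principal groupoids. The second follows from the homeomorphism $Y_0\cong X_0$ and Propositions \ref{Thin} and \ref{IsExtension}. Next, if a closed subset of $Y$ has dense image then it maps onto $X$, so it contains $Y_0$ and is all of $Y$. Applying this to the closure of the free units or of an orbit deals with topological principality and minimality. Lastly, an isolated point of $Y$ would yield an isolated point of $Y_0\cong X_0$ and hence of $X$.
\end{proof}

\section{Norms and Isomorphisms}

We keep the notation of \S\ref{Construction} and add the following standing assumption.
\begin{center}
\textbf{$\rho$ is a line bundle over $\Gamma$ and $\rho'=\rho_\phi$ is its pullback to $\Delta_E$.}
\end{center}

\subsection{Norms}

\begin{prp}\label{Isometric}
The inclusion $\mathcal{C}^\rho_\mathsf{c}\subseteq\mathcal{C}^{\rho'}_\mathsf{c}$ is isometric for both the reduced and the full norms. An element of $\mathcal{C}^\rho_\mathsf{r}$ has meagre support precisely when its image in $\mathcal{C}^{\rho'}_\mathsf{r}$ does.
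\end{prp}

\begin{proof}
The regular representation at $y\in Y$ restricts to the regular representation at $p(y)$, which deals with the reduced norm. The resulting map on $\mathcal{C}^\rho_\mathsf{r}$ still pulls back sections. Over each of the countably many slices $T_i$, the map $\phi$ is a copy of $p$ over $\mathsf{s}[T_i]$, so the last statement follows from Corollary \ref{Permanence}.

The inclusion is certainly contractive for the full norms. Conversely, take any *-representation $\eta$ of $\mathcal{C}^\rho_\mathsf{c}$ on a Hilbert space. First we extend $\eta$ to the *-algebra $\mathcal{A}$ spanned by the bounded Borel sections supported in compact open slices. By the spectral theorem, $\eta$ extends from $\mathcal{C}_\mathsf{c}(X)$ to the bounded Borel functions on $X$. Take a unitary section $t_i$ on $T_i$ and, for bounded Borel $a$ supported in $T_i$, let $\eta_i(a)=\eta(t_i)\eta(t_i^*a)$. This agrees with $\eta$ on $\mathcal{C}^\rho(T_i)$ and takes bounded pointwise convergent sequences to *-strongly convergent sequences. Taking iterated limits of continuous sections, we see that $\eta_i$ and $\eta_l$ agree on sections supported in the open slice $T_i\cap T_l$ and that these maps respect products and adjoints. Cutting sections along the disjoint Borel sets $T_i\setminus\bigcup_{l<i}T_l$, the maps $\eta_i$ thus combine to give the required extension.

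Ordering each fibre of $p$ lexicographically via \eqref{Embedding} yields Borel maps $y_1,y_2:X\rightarrow Y$ with $p^{-1}\{z\}=\{y_1(z),y_2(z)\}$. We then have a Borel homomorphism $\kappa$ from $\Gamma$ to the permutations of $\{1,2\}$, trivial over $X_0$, such that $\gamma\cdot y_j(\mathsf{s}(\gamma))=y_{\kappa(\gamma)j}(\mathsf{r}(\gamma))$. So we have a *-homomorphism $\Theta:\mathcal{C}^{\rho'}_\mathsf{c}\rightarrow M_2(\mathcal{A})$ given by
\[\Theta(b)_{ij}(\gamma)=\begin{cases}b(\gamma,y_j(\mathsf{s}(\gamma)))&\text{if }\kappa(\gamma)j=i\\0&\text{otherwise}.\end{cases}\]
Applying $\eta$ to each entry yields a representation $\eta'$ of $\mathcal{C}^{\rho'}_\mathsf{c}$. For $a\in\mathcal{C}^\rho_\mathsf{c}$, the four entries of $\Theta(a)$ add up to $2a$, so $\eta(a)$ is the compression of $\eta'(a)$ by the isometry $\xi\mapsto(\xi,\xi)/\sqrt{2}$. Thus $\|\eta(a)\|\leq\|\eta'(a)\|$, as required.
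\end{proof}

So we have separable C*-algebras $A\subseteq A'$ and a projection $e\in A'$ given by
\[A=\mathcal{C}^\rho_\mathsf{f},\qquad A'=\mathcal{C}^{\rho'}_\mathsf{f}\qquad\text{and}\qquad e=1_V.\]
Away from $K$, the function $e$ is just $\theta$, so
\begin{equation}\label{OffK}
e1_N\in\mathcal{C}_\mathsf{c}(X)\qquad\text{for all clopen }N\subseteq X\text{ disjoint from }K.
\end{equation}

\begin{prp}\label{Generation}
The C*-algebra $A'$ is generated by $A$ and $e$.
\end{prp}

\begin{proof}
If $t$ is a unitary section on $T_i$ then $t^*et=1_{T_i^{-1}\cdot V}$. These functions and $\mathcal{C}_0(X)$ generate $\mathcal{C}_0(Y)$, by \eqref{Embedding} and the Stone-Weierstrass theorem. Every compact open slice of $\Delta_E$ is a finite disjoint union of compact open slices each lying in some $\phi^{-1}[T_i]$. So $\mathcal{C}^{\rho'}_\mathsf{c}$ is spanned by products $tg$ with $t\in\mathcal{C}^\rho_\mathsf{c}$ and $g\in\mathcal{C}_\mathsf{c}(Y)$.
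\end{proof}

\subsection{Fading Flips}

We now come to the key step.

\begin{lem}\label{Fading}
For each $n\in\mathbb{N}$, we have unitaries $(u_{n,m})_{m>n}$ in the unitisation of $A'$ such that $u_{n,m}^*eu_{n,m}\in A$, for all sufficiently large $m$, and
\begin{equation}\label{AlmostCentral}
\limsup_{m\rightarrow\infty}\|u_{n,m}a-au_{n,m}\|\leq\frac{\pi}{n}\|a\|_\infty\qquad\text{for all }i\leq n\text{ and }a\in\mathcal{C}^\rho(T_i).
\end{equation}
\end{lem}

\begin{proof}
Write $U=U_n$, $F=F_n$ and $\lambda=\lambda_n$. For each $\omega\in F$, fix a unitary section $t_\omega$ on $S_\omega U$. Then $t_\omega^*t_\omega=1_U$ and the projections $P_\omega=t_\omega t_\omega^*=1_{S_\omega\cdot U}$ are orthogonal.

First we define the flip over $U$. Given $m>n$, let $L=U\cap K_m$. Then $\sigma_m$ swaps the two compact open halves $L_0$ and $L_1$ of $L$ on which the $m$th digit is $0$ and $1$ respectively. Take a unitary section $t$ on $\sigma_mL_0$ and let $v=t+t^*$. Then $v^2=1_L$ and, for any $g\in\mathcal{C}_\mathsf{c}(Y)$, $vgv$ is the function $y\mapsto g(\sigma_m\cdot y)$ on $p^{-1}[L]$. By \eqref{Odd},
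\[vev=1_L-e1_L\qquad\text{and}\qquad v1_{L_1}v=1_L-1_{L_1}.\]
So $v$ anticommutes with $e1_L-1_{L_1}$ and hence commutes with the projection $c=(e1_L-1_{L_1})^2$, which indicates where $e$ disagrees with the $m$th digit. Thus
\[h=\tfrac{1}{2}(c-vc)\leq1_U\]
is also a projection and $\exp(\mathrm{i}\pi h)=1-2h=1-c+vc$. This unitary satisfies
\begin{equation}\label{Swap}
(1-2h)e1_U(1-2h)=(1-c)e1_U+c(1-e)=e1_{U\setminus L}+1_{L_1}\in\mathcal{C}(U),
\end{equation}
by \eqref{OffK}. Also, for any $g\in\mathcal{C}(U)$,
\begin{equation}\label{Continuity}
\|gh-hg\|\leq\sup_{y\in L}|g(\sigma_m\cdot y)-g(y)|.
\end{equation}
As $\sigma_m$ moves points an $\mathsf{m}$-distance less than $1/(m-1)$, the right side tends to $0$ as $m\rightarrow\infty$. If $g$ is locally constant, it even equals $0$ for large $m$.

Next we spread the flip out over $F$ by defining
\[H=\sum_{\omega\in F}\lambda(\omega)t_\omega ht_\omega^*\qquad\text{and}\qquad u=u_{n,m}=\exp(\mathrm{i}\pi H).\]
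Let $P=\sum_\omega P_\omega$, $u_\omega=\exp(\mathrm{i}\pi\lambda(\omega)h)$ and $e_\omega=t_\omega^*et_\omega$. Then $u=1-P+\sum_\omega t_\omega u_\omega t_\omega^*$. As $e$ commutes with each $P_\omega$, it follows that
\[u^*eu=(1-P)e+\sum_{\omega\in F}t_\omega u_\omega^*e_\omega u_\omega t_\omega^*.\]
The first term lies in $A$, by \eqref{OffK}, as $P\geq1_{K_n}$. If $\omega\in\Omega_n$ then $u_\omega=1-2h$ and $e_\omega$ is either $e1_U$ or $1_U-e1_U$, by \eqref{SameSlices} and \eqref{Odd}. So the corresponding term lies in $A$, by \eqref{Swap}. If $\omega\in F\setminus\Omega_n$ then $S_\omega\cdot U$ is disjoint from $K_n$, so $e_\omega$ is a locally constant function in $\mathcal{C}(U)$ which does not depend on $m$. For large $m$ it commutes with $h$, by \eqref{Continuity}, and again the corresponding term lies in $A$. Thus $u^*eu\in A$, for large $m$.

For \eqref{AlmostCentral}, take $T=T_i$ with $i\leq n$ and $a\in\mathcal{C}^\rho(T)$. Recall that $U$ is $(F,C)$-small when $C$ is $T$, $\mathsf{s}[T]$ or $\mathsf{r}[T]$. So $at_\omega=0$, for $\omega\in F\setminus\mathsf{s}[T]$, and $t_\omega^*a=0$, for $\omega\in F\setminus\mathsf{r}[T]$. If $\omega$ and $\omega'=T\cdot\omega$ both lie in $F$ then $S_{\omega'}US_\omega^{-1}\subseteq T$ and hence
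\[aP_\omega=P_{\omega'}a=t_{\omega'}g_\omega t_\omega^*,\qquad\text{where}\qquad g_\omega=t_{\omega'}^*at_\omega\in\mathcal{C}(U).\]
Here $\|g_\omega\|\leq\|a\|_\infty$ and $g_\omega$ does not depend on $m$. As $F$ contains all neighbours of the support of $\lambda$, it follows that
\[aH-Ha=\sum t_{\omega'}\big(\lambda(\omega)g_\omega h-\lambda(\omega')hg_\omega\big)t_\omega^*,\]
where the sum runs over all such pairs $(\omega,\omega')$. As $T$ is a slice, distinct pairs differ in both coordinates. The summands therefore have orthogonal sources and orthogonal ranges, so the norm of the sum is the maximum of their norms. As $|\lambda(\omega)-\lambda(\omega')|\leq1/n$, this gives
\[\|aH-Ha\|\leq\frac{1}{n}\|a\|_\infty+\max_\omega\|g_\omega h-hg_\omega\|.\]
Now \eqref{AlmostCentral} follows from \eqref{Continuity} and the inequality $\|au-ua\|\leq\pi\|aH-Ha\|$.
\end{proof}

\begin{thm}\label{Isomorphism}
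The inclusion $\mathcal{C}^\rho_\mathsf{f}\subseteq\mathcal{C}^{\rho'}_\mathsf{f}$ is approximately unitarily equivalent to an isomorphism, which descends to isomorphisms
\[\mathcal{C}^\rho_\mathsf{r}\cong\mathcal{C}^{\rho'}_\mathsf{r}\qquad\text{and}\qquad\mathcal{C}^\rho_\mathsf{e}\cong\mathcal{C}^{\rho'}_\mathsf{e}.\]
\end{thm}

\begin{proof}
For each $i$, take a dense sequence $(a_{ij})_j$ in the unit ball of $\mathcal{C}^\rho(T_i)$. By Lemma \ref{Fading}, for each $n$ we can choose $m$ so that $u_n=u_{n,m}$ satisfies $u_n^*eu_n\in A$ and $\|u_na_{ij}-a_{ij}u_n\|\leq4/n$, for all $i,j\leq n$. Then $\|u_na-au_n\|\rightarrow0$, for all $a\in A$. The elements $b\in A'$ with $\mathrm{dist}(u_n^*bu_n,A)\rightarrow0$ form a C*-subalgebra containing $A$ and $e$, which must be all of $A'$, by Proposition \ref{Generation}. So Proposition \ref{Intertwining} yields the required isomorphism $\Psi$.

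Let $I$ be the kernel of the quotient map from $A'$ to $\mathcal{C}^{\rho'}_\mathsf{r}$ or $\mathcal{C}^{\rho'}_\mathsf{e}$. By Proposition \ref{Isometric}, $\Psi^{-1}[I]=A\cap I$ is the kernel of the quotient map from $A$ to $\mathcal{C}^\rho_\mathsf{r}$ or $\mathcal{C}^\rho_\mathsf{e}$ respectively. So $\Psi$ descends to these quotients.
\end{proof}

\section{Groupoids and Actions}

\subsection{Reading the Markers}

It remains to tell the extensions $\Delta_E$ apart. Note that the tower in \S\ref{TheTower} does not depend on $E$. We give each $Y_E$ the metric $d$ of the pulled back gauge, so $p$ is an isometry on each orbit.

\begin{prp}\label{Recognition}
If $(V_E,d)$ and $(V_{E'},d)$ are isometric then $E=E'$.
\end{prp}

\begin{proof}
Let $V^n=V_E\cap p^{-1}[U_n]$, so $V^0=V_E$. It suffices to show that both the subset $V^n$ and whether $n\in E$ can be read off from the metric space $V^{n-1}$, by a rule independent of $E$. Let $q_j$ and $\delta_j$ be as in stage $n$ of the tower and, for $y\in V^{n-1}$, let
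\[\nu(y)=d(y,V^{n-1}\setminus\{y\}).\]
As $\theta=1_{M_n}$ on $U_{n-1}\setminus K_n$, the set $V^{n-1}$ lies over $Q_{n,1}\cup\cdots\cup Q_{n,5}$ and contains every point over $Q_{n,1}\cup Q_{n,2}$. It contains a point over $Q_{n,4}$ precisely when $n\in E$.

Say $y\in V^{n-1}$ lies over $Q_{n,j}$, so $p(y)=S_{q_j}\cdot z$ with $z\in U_n$. As $U_n$ is $(F_n,C_k)$-small for all $k\leq\delta_5$, the only points of $Q_{n,1}\cup\cdots\cup Q_{n,5}$ within distance $\delta_5$ of $p(y)$ are the five points $S_{q_i}\cdot z$, and these lie at distance exactly $d(q_i,q_j)$. Thus
\[\nu(y)=\min\{d(q_i,q_j):i\in I\setminus\{j\}\},\]
for some $I$ with $\{1,2\}\subseteq I\subseteq\{1,\ldots,5\}$. By \eqref{Spacing}, $\nu(y)\leq\delta_2$ if $j\leq2$, while $\delta_{j-1}<\nu(y)\leq\delta_j$ if $j\geq3$. As $U_n=Q_{n,3}$, we conclude that
\[V^n=\{y\in V^{n-1}:\delta_2<\nu(y)\leq\delta_3\},\]
and that $n\in E$ precisely when $\delta_3<\nu(y)\leq\delta_4$, for some $y\in V^{n-1}$.
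\end{proof}

Ample groupoids $\Gamma$ and $\Lambda$ are \emph{stably isomorphic} if $\Gamma\times R\cong\Lambda\times R$, where $R$ is the discrete groupoid $\mathbb{N}\times\mathbb{N}$. For Hausdorff ample groupoids, this is the same as groupoid (Morita) equivalence (see \cite{CarlsenRuizSims2017}).

\begin{thm}\label{Main}
Let $\Gamma$ be an ample groupoid with a free unit which is recurrent for some word gauge. Then $\Gamma$ has continuum many extensions, stably isomorphic neither to $\Gamma$ nor to each other, such that every line bundle $\rho$ over $\Gamma$ satisfies
\[\mathcal{C}^{\rho_\phi}_\mathsf{f}\cong\mathcal{C}^\rho_\mathsf{f},\qquad\mathcal{C}^{\rho_\phi}_\mathsf{r}\cong\mathcal{C}^\rho_\mathsf{r}\qquad\text{and}\qquad\mathcal{C}^{\rho_\phi}_\mathsf{e}\cong\mathcal{C}^\rho_\mathsf{e}.\]
These extensions also have all the properties listed in Corollary \ref{Permanence}.
\end{thm}

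\begin{proof}
Construct the extensions $\Delta_E$ from the given word gauge $(C^k)$. We claim that any ample groupoid $\Lambda$ has an open subgroupoid isomorphic to $\Delta_E$ for only countably many $E$. Indeed, an isomorphism $\psi$ onto such a subgroupoid yields two compact open subsets of $\Lambda$, namely $\psi[\phi^{-1}[C]]$ and $\psi[V_E]$. The word gauge of the first defines a metric on the second, which makes it isometric to $(V_E,d)$. So this pair determines $E$, by Proposition \ref{Recognition}. As there are only countably many such pairs, this proves the claim.

Applying the claim to $\Lambda\times R$, we see that only countably many $\Delta_E$ are stably isomorphic to any given $\Lambda$. As there are continuum many $E$, we get continuum many stable isomorphism classes. The rest is Theorem \ref{Isomorphism}.
\end{proof}

In fact, these extensions cannot even be classified by real numbers.

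\begin{cor}
In the situation of Theorem \ref{Main}, no Borel function $\iota$ from the subsets of $\mathbb{N}$ to $\mathbb{R}$ satisfies $\iota(E)=\iota(E')\Leftrightarrow\Delta_E\cong\Delta_{E'}$.
\end{cor}

\begin{proof}
If $E\triangle E'$ is finite then $\theta_E+\theta_{E'}$ vanishes near $K$, so it extends by zero to a locally constant function $g$ on $X$. Then $(y,f)\mapsto(y,f+g)$ is an equivariant homeomorphism from $Y_E$ onto $Y_{E'}$. By the topological zero-one law, $\iota$ would be constant on a comeagre set. But we have just seen that its fibres are countable.
\end{proof}

\subsection{Diagonals}

Recall that an ample groupoid is \emph{AF} if it is principal and every compact subset lies in a compact open subgroupoid. Among principal groupoids, these are the only ones to which Theorem \ref{Main} does not apply.

\begin{prp}\label{NotAF}
Every principal ample groupoid $\Gamma$ which is not AF has a unit which is recurrent for some word gauge.
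\end{prp}

\begin{proof}
Take compact open $C=C^{-1}\supseteq\mathsf{s}[C]$ which lies in no compact open subgroupoid, so $C^{k+1}\neq C^k$, for all $k$. The sets $\mathsf{s}[C^{k+1}\setminus C^k]$ are then non-empty and compact. They also decrease, for if $\alpha\in C$, $\beta\in C^{k+1}$ and $\alpha\beta\notin C^{k+1}$ then $\beta\notin C^k$. So their intersection is non-empty and compact. As $\Gamma$ is principal, it consists precisely of the units with infinite orbit under the open subgroupoid $\Lambda=\bigcup_kC^k$. It is thus $\Lambda$-invariant and contains a minimal non-empty closed $\Lambda$-invariant subset $M$. For any $x\in M$, the accumulation points of the infinite set $\Lambda\cdot x$ form a non-empty closed $\Lambda$-invariant subset of $M$. So they include $x$, i.e. $x$ is recurrent for $(C^k)$.
\end{proof}

By \cite{Kumjian1986} and \cite{Renault2008}, the pairs $(A,D)$, where $A$ is a separable C*-algebra and $D$ is a C*-diagonal with totally disconnected spectrum, are up to isomorphism the pairs $(\mathcal{C}^\rho_\mathsf{r},\mathcal{C}_0(\Gamma^0))$, where $\rho$ is a line bundle over a principal ample groupoid $\Gamma$. Moreover, the pair determines $\Gamma$, its \emph{Weyl groupoid}, up to isomorphism. Two diagonals of $A$ are \emph{conjugate} if an automorphism of $A$ takes one onto the other.

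\begin{cor}\label{Diagonals}
Let $A$ be a separable C*-algebra with a diagonal $D$ whose spectrum is totally disconnected. Assume that $A$ is not AF or, more generally, that the Weyl groupoid of $(A,D)$ is not AF. Then $A$ has continuum many pairwise non-conjugate diagonals with totally disconnected spectrum. If $D$ has Cantor spectrum then so do all of these.
\end{cor}

\begin{proof}
Line bundles over compact principal ample groupoids are trivial, so if the Weyl groupoid is AF then so is $A$. If it is not AF then Proposition \ref{NotAF} and Theorem \ref{Main} yield continuum many principal extensions $\Gamma\ltimes Y$ with $\mathcal{C}^{\rho_\phi}_\mathsf{r}\cong A$. The images of the diagonals $\mathcal{C}_0(Y)$ in $A$ have pairwise non-isomorphic Weyl groupoids.
\end{proof}

\begin{xpl}
In \cite{KopsacheilisWinter2025}, the CAR algebra is realised as the crossed product of a free Cantor action of a group containing $\mathbb{Z}$. The corresponding groupoid is not AF, so the CAR algebra has continuum many non-conjugate Cantor spectrum diagonals.
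\end{xpl}

\subsection{Group Actions}

Finally we specialise to transformation groupoids $G\ltimes X$ with the trivial line bundle. Recall from \cite[Theorem 1.2]{Li2018} that topologically free actions are continuously orbit equivalent precisely when their transformation groupoids are isomorphic.

\begin{thm}\label{Actions}
Let a countable group $G$ act on the Cantor set $X$. Say some $x\in X$ has trivial stabiliser and is not isolated in its orbit. Then we have continuum many pairwise non-conjugate actions of $G$ on Cantor sets $Y$ with
\[\mathcal{C}(Y)\rtimes_\mathsf{r}G\cong\mathcal{C}(X)\rtimes_\mathsf{r}G\qquad\text{and}\qquad\mathcal{C}(Y)\rtimes G\cong\mathcal{C}(X)\rtimes G.\]
Each $Y$ is an at most two-to-one extension of $X$ which is one-to-one over a dense $G_\delta$ that is conull for every invariant probability measure. If $X$ is free, topologically free, minimal or a subshift then so is each $Y$.

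If $x$ is not isolated in its orbit under some finitely generated subgroup, then we can further ensure that no two of the groupoids $G\ltimes Y$ are stably isomorphic.
\end{thm}

\begin{proof}
Let $G_k$ be the ball of radius $k$ for some proper length function on $G$. Then $x$ is a free unit of $\Gamma=G\ltimes X$ which is recurrent for the gauge $(G_k\times X)$. So we get actions on spaces $Y_E$ with $\Delta_E=G\ltimes Y_E$, and these have the required crossed products, by Theorem \ref{Isomorphism}. If the translates of a finite clopen partition separate the points of $X$ then these, together with the translates of $V_E$, separate the points of $Y_E$. So $Y_E$ is a subshift if $X$ is. The other properties come from Proposition \ref{Thin} and Corollary \ref{Permanence}.

A conjugacy from $Y_E$ to a given $G$-space $Y$ is an isometry for the metrics defined by $(G_k)$. The image of $V_E$ is then a clopen subset of $Y$ which determines $E$, by Proposition \ref{Recognition}. So only countably many $Y_E$ are conjugate to $Y$, and we get continuum many conjugacy classes. For the last statement, use instead the word gauge of a finite generating set of the subgroup and apply Theorem \ref{Main}.
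\end{proof}

\begin{cor}\label{FreeActions}
Let a countably infinite group $G$ act freely on the Cantor set $X$. The free Cantor actions of $G$ with reduced crossed product isomorphic to $\mathcal{C}(X)\rtimes_\mathsf{r}G$ fall into continuum many conjugacy classes. They fall into
\begin{enumerate}
\item exactly one continuous orbit equivalence class if $G$ is locally finite.
\item continuum many continuous orbit equivalence classes otherwise.
\end{enumerate}
\end{cor}

\begin{proof}
Take an infinite subgroup $G'$, which we can choose to be finitely generated unless $G$ is locally finite. As in the proof of Proposition \ref{NotAF}, no point of a minimal closed $G'$-invariant subset is isolated in its $G'$-orbit. So Theorem \ref{Actions} yields the first statement and (2). If $G$ is locally finite then all its free Cantor actions have AF groupoids. AF groupoids on the Cantor set with isomorphic C*-algebras are isomorphic (see \cite{Krieger1980} or \cite[Theorem 5.7]{Power1992}), which proves (1).
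\end{proof}

\begin{xpl}
Say $G$ is finitely generated and acts topologically freely on the Cantor set with a dense orbit. A generic point then has trivial stabiliser and dense orbit, so all of Theorem \ref{Actions} applies. In particular, any topologically free minimal subshift over an infinite finitely generated group shares its crossed products with continuum many inequivalent minimal subshifts. The theorem also applies to the full shift $\{0,1\}^G$ of an infinite ICC property (T) group, even though the corresponding Bernoulli action is W*-superrigid, by \cite{Ioana2011}.
\end{xpl}

\begin{xpl}
Let the free group $\mathbb{F}_2$ act on its profinite completion $X$. The factor $L^\infty(X)\rtimes\mathbb{F}_2$ has a unique Cartan subalgebra up to unitary conjugacy, by \cite{OzawaPopa2010}. Yet $\mathcal{C}(X)\rtimes_\mathsf{r}\mathbb{F}_2$ is the crossed product of continuum many free minimal uniquely ergodic Cantor actions of $\mathbb{F}_2$, no two of which are continuously orbit equivalent. All of them are measurably conjugate to $X$, so the failure of rigidity takes place entirely on a null set, which the von Neumann algebra cannot see.
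\end{xpl}

\begin{thebibliography}{KOS03}

\bibitem[Ber74]{Berg1974}
I.~D. Berg. On approximation of normal operators by weighted shifts. \emph{Michigan Math. J.}, 21:377--383, 1974.

\bibitem[BH94]{BoyleHandelman1994}
M.~Boyle and D.~Handelman. Entropy versus orbit equivalence for minimal homeomorphisms. \emph{Pacific J. Math.}, 164:1--13, 1994.

\bibitem[Bic23]{Bice2023}
T.~Bice. Sections of Fell bundles over \'etale groupoids. arXiv preprint, 2023.

\bibitem[CRS17]{CarlsenRuizSims2017}
T.~M. Carlsen, E.~Ruiz, and A.~Sims. Equivalence and stable isomorphism of groupoids, and diagonal-preserving stable isomorphism of graph C*-algebras and Leavitt path algebras. \emph{Proc. Amer. Math. Soc.}, 145:1581--1592, 2017.

\bibitem[DPS21]{DeeleyPutnamStrung2021}
R.~J. Deeley, I.~F. Putnam, and K.~R. Strung. Non-homogeneous extensions of Cantor minimal systems. \emph{Proc. Amer. Math. Soc.}, 149:2081--2089, 2021.

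\bibitem[GJS16]{GaoJacksonSeward2016}
S.~Gao, S.~Jackson, and B.~Seward. Group colorings and Bernoulli subflows. \emph{Mem. Amer. Math. Soc.}, 241, 2016.

\bibitem[Gli61]{Glimm1961}
J.~Glimm. Locally compact transformation groups. \emph{Trans. Amer. Math. Soc.}, 101:124--138, 1961.

\bibitem[GPS95]{GiordanoPutnamSkau1995}
T.~Giordano, I.~F. Putnam, and C.~F. Skau. Topological orbit equivalence and C*-crossed products. \emph{J. Reine Angew. Math.}, 469:51--111, 1995.

\bibitem[GPS04]{GiordanoPutnamSkau2004}
T.~Giordano, I.~F. Putnam, and C.~F. Skau. Affable equivalence relations and orbit structure of Cantor dynamical systems. \emph{Ergodic Theory Dynam. Systems}, 24:441--475, 2004.

\bibitem[Ioa11]{Ioana2011}
A.~Ioana. W*-superrigidity for Bernoulli actions of property (T) groups. \emph{J. Amer. Math. Soc.}, 24:1175--1226, 2011.

\bibitem[KM21]{KwasniewskiMeyer2021}
B.~K. Kwa\'sniewski and R.~Meyer. Essential crossed products for inverse semigroup actions: simplicity and pure infiniteness. \emph{Doc. Math.}, 26:271--335, 2021.

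\bibitem[KOS03]{KishimotoOzawaSakai2003}
A.~Kishimoto, N.~Ozawa, and S.~Sakai. Homogeneity of the pure state space of a separable C*-algebra. \emph{Canad. Math. Bull.}, 46:365--372, 2003.

\bibitem[Kri80]{Krieger1980}
W.~Krieger. On a dimension for a class of homeomorphism groups. \emph{Math. Ann.}, 252:87--95, 1980.

\bibitem[Kum86]{Kumjian1986}
A.~Kumjian. On C*-diagonals. \emph{Canad. J. Math.}, 38:969--1008, 1986.

\bibitem[KW25]{KopsacheilisWinter2025}
G.~Kopsacheilis and W.~Winter. Paper-folding models for the CAR algebra. arXiv:2508.04837, 2025.

\bibitem[Li18]{Li2018}
X.~Li. Continuous orbit equivalence rigidity. \emph{Ergodic Theory Dynam. Systems}, 38:1543--1563, 2018.

\bibitem[LR19]{LiRenault2019}
X.~Li and J.~Renault. Cartan subalgebras in C*-algebras. Existence and uniqueness. \emph{Trans. Amer. Math. Soc.}, 372:1985--2010, 2019.

\bibitem[OP10]{OzawaPopa2010}
N.~Ozawa and S.~Popa. On a class of $\mathrm{II}_1$ factors with at most one Cartan subalgebra. \emph{Ann. of Math.}, 172:713--749, 2010.

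\bibitem[Pow92]{Power1992}
S.~C. Power. \emph{Limit algebras: an introduction to subalgebras of C*-algebras}. Pitman Research Notes in Mathematics 278. Longman, 1992.

\bibitem[Put21]{Putnam2021}
I.~F. Putnam. An excision theorem for the K-theory of C*-algebras, with applications to groupoid C*-algebras. \emph{M\"unster J. Math.}, 14, 2021. arXiv:2008.09705.

\bibitem[PV14]{PopaVaes2014}
S.~Popa and S.~Vaes. Unique Cartan decomposition for $\mathrm{II}_1$ factors arising from arbitrary actions of free groups. \emph{Acta Math.}, 212:141--198, 2014.

\bibitem[Ren08]{Renault2008}
J.~Renault. Cartan subalgebras in C*-algebras. \emph{Irish Math. Soc. Bull.}, 61:29--63, 2008.

\bibitem[R{\o}r02]{Rordam2002}
M.~R{\o}rdam. Classification of nuclear, simple C*-algebras. In \emph{Encyclopaedia Math. Sci.} 126, pages 1--145. Springer, 2002.

\bibitem[Sug07]{Sugisaki2007}
F.~Sugisaki. On the subshift within a strong orbit equivalence class for minimal homeomorphisms. \emph{Ergodic Theory Dynam. Systems}, 27:971--990, 2007.

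\bibitem[\v{S}W13]{SpakulaWillett2013}
J.~\v{S}pakula and R.~Willett. On rigidity of Roe algebras. \emph{Adv. Math.}, 249:289--310, 2013.

\end{thebibliography}

\end{document}
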